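# Homogenization of the wave equation with random coefficients in $\mathbb R^d$: operator error estimates up to the Rayleigh time

Claude

*Autonomous unpublished manuscript*

**Abstract.** In $L_2(\mathbb R^d)$, $d\ge2$, we study the operator $\mathcal A_\varepsilon=-\operatorname{div}g(x/\varepsilon)\nabla$, where $g$ is a uniformly elliptic random matrix depending locally on independent variables. The contrast need not be small. The operators $\cos(\tau\mathcal A_\varepsilon^{1/2})$ and $\mathcal A_\varepsilon^{-1/2}\sin(\tau\mathcal A_\varepsilon^{1/2})$ are approximated by the same functions of a deterministic differential operator with constant coefficients. The error, in the norm of operators from a Sobolev space to the mean square $L_2$-space, is $O(\varepsilon^{-\delta}(\varepsilon+\varepsilon^{d/2}|\tau|^{1/2}))$ for every $\delta>0$. Thus homogenization holds for $\tau=O(\varepsilon^{-\alpha})$ with any $\alpha<d$. The exponent $d$ is shown to be sharp for estimates with a power rate.

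## Introduction

This paper deals with the following question: for how long does a long wave in a random medium behave like a wave in a homogeneous one?

### 0.1. The class of operators

Let $d\ge2$ and $Q=[0,1)^d$. Let $\omega_j$, $j\in\mathbb Z^d$, be independent identically distributed random variables on a probability space $\Omega$, with values in a Polish space. We assume throughout that
$$g(j+y)=\mathfrak g\big(y,(\omega_{j+j'})_{|j'|_\infty\le R}\big),\qquad j\in\mathbb Z^d,\ y\in Q.\tag{0.1}$$
Here $R$ is fixed, and $\mathfrak g$ is a measurable function whose values are real symmetric matrices with $\mathbf 1\le\mathfrak g\le\Lambda\mathbf 1$. Random checkerboards, Poisson inclusions of bounded size and periodic media are all of this form. We put
$$\mathcal A=D^*g(x)D,\qquad \mathcal A_\varepsilon=D^*g(x/\varepsilon)D,\qquad \mathcal A^0=D^*g^0D,$$
where $D=-i\nabla$ and $g^0$ is the usual effective matrix. It satisfies $\mathbf 1\le g^0\le\Lambda\mathbf 1$. Errors are measured in $\mathfrak L=L_2(\Omega\times\mathbb R^d)$.

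### 0.2. Operator error estimates for periodic media

Birman and Suslina [BSu1, BSu2] treated periodic homogenization as a threshold effect at the bottom of the spectrum, and obtained estimates in operator norms. Dorodnyi and Suslina [DSu] determined the sharp form of such estimates for hyperbolic equations. For real periodic $g$, they proved that
$$\|\cos(\tau\mathcal A_\varepsilon^{1/2})-\cos(\tau(\mathcal A^0)^{1/2})\|_{H^{3/2}\to L_2}\le C(1+|\tau|)^{1/2}\varepsilon,\tag{0.2}$$
together with an $(H^{1/2}\to L_2)$-estimate for the sine operator. At times of order $\varepsilon^{-2}$, a dispersive term has to be added to the effective equation; see [SaSy].

### 0.3. Known results for random media

The quantitative elliptic theory is well developed; see [AS, GNO, GO] and the book [AKM]. For waves, Rayleigh's law predicts that a wave with wave number $|k|\ll1$ is scattered at the rate $|k|^{d+1}$. Hence one expects a deterministic description for $|\tau|\ll\varepsilon^{-d}$. We call $\varepsilon^{-d}$ the *Rayleigh time*.

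The closest rigorous results are due to Benoit and Gloria [BG] and to Duerinckx, Gloria and Ruf [DGR]. They are based on higher order correctors. Even for rapidly decaying correlations, stationary correctors exist only up to an order of about $d/2$, and the resulting error is multiplied by $|\tau|$. This gives $\tau=O(\varepsilon^{-\alpha})$ with $\alpha<d/2$, which to our knowledge is the best range obtained so far. It contains the dispersive time $\varepsilon^{-2}$ only if $d\ge5$. The one-dimensional problem is studied in [SchS].

### 0.4. Main results

We construct an even real polynomial $P(k)=\langle g^0k,k\rangle+O(|k|^4)$ of degree at most $d+1$. It plays the role of the first band function. As in [BG], we add a term of higher order to make it positive. Let $2l\in\{d+2,d+3\}$, choose $\varkappa\ge0$ so that
$$P_\flat(k):=P(k)+\varkappa|k|^{2l}\ge|k|^2/2,\qquad k\in\mathbb R^d,$$
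and put $\mathcal A^\flat_\varepsilon=\varepsilon^{-2}P_\flat(\varepsilon D)$. For $d=2$ one may take $\mathcal A^\flat_\varepsilon=\mathcal A^0$.

We prove that, for every $\delta>0$, all $\tau\in\mathbb R$ and $0<\varepsilon\le1$,
$$\|\cos(\tau\mathcal A_\varepsilon^{1/2})-\cos(\tau(\mathcal A_\varepsilon^\flat)^{1/2})\|_{H^{(d+1)/2}\to\mathfrak L}\le C_\delta\,\varepsilon^{-\delta}\big(\varepsilon+\varepsilon^{d/2}|\tau|^{1/2}\big),\tag{0.3}$$
$$\|\mathcal A_\varepsilon^{-1/2}\sin(\tau\mathcal A_\varepsilon^{1/2})-(\mathcal A_\varepsilon^\flat)^{-1/2}\sin(\tau(\mathcal A_\varepsilon^\flat)^{1/2})\|_{H^{(d-1)/2}\to\mathfrak L}\le C_\delta\,\varepsilon^{-\delta}\big(\varepsilon+\varepsilon^{d/2}|\tau|^{1/2}\big).\tag{0.4}$$
See Theorem 8.1. This extends the range $\alpha<d/2$ to $\alpha<d$. We also show that (0.2) and its analog for the sine hold for all media (0.1), up to a factor $\varepsilon^{-\delta}$ (Theorem 8.2).

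Next, consider a nontrivial scalar checkerboard, and let $d-1<\alpha<d$. Then every approximation of the cosine by Fourier multipliers has an error of at least $c\,\varepsilon^{(d-\alpha)/2}|\log\varepsilon|^{-1/2}$ at some time $\tau\le\varepsilon^{-\alpha}$ (Theorem 9.1). So the term $\varepsilon^{d/2}|\tau|^{1/2}$ in (0.3) has the correct order, and no power rate is possible on $[0,\varepsilon^{-d}]$. We do not describe the solutions beyond the Rayleigh time.

### 0.5. Method

The form of our estimates and of the sharpness statement follows [DSu]. As in that paper, the evolutions are compared for each quasimomentum $k$. The first threshold characteristic that the effective operator fails to reproduce then determines the Sobolev exponent and the dependence on $\tau$. The same characteristic yields the lower bounds.

In [DSu] this characteristic is a Taylor coefficient of an isolated eigenvalue. In a random medium, the eigenvalue is replaced by a probability measure $\nu_k$ (compare [DSh]), and the relevant characteristic is its width. Our central result, Theorem 6.1, bounds $\nu_k$ by a Lorentzian with center $P(k)$ and width $|k|^{d+2-\delta}$.

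For weak random potentials, spectral concentration of this kind was obtained in [SSW, B1]. The use of matrix concentration inequalities in that problem is due to Black, Drogin and Hernández; see [BDH]. Our problem has no small coupling constant. To produce one, we pass to the resolvent and eliminate the high frequencies by a Schur complement. The elliptic theory and the matrix Efron–Stein inequality of [PMT] show that the remaining operator fluctuates by about $\varepsilon^{d/2}$. The polynomial $P$ is found by comparing neighboring dyadic scales, so higher order correctors are not needed. For related expansions of the averaged elliptic operator, see [B2, Du].

### 0.6. Plan of the paper

Chapter 1 (§§1, 2) contains the abstract tools. Chapter 2 (§§3–7) studies the measures $\nu_k$. Chapter 3 (§§8–10) contains the homogenization results, their sharpness, and the application to the Cauchy problem.

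### 0.7. Notation

The symbol $\|\cdot\|$ denotes a Hilbert space norm or the corresponding operator norm, and $\|\cdot\|_{p\to q}$ is the $(L_p\to L_q)$-norm. The Fourier transform is unitary. Constants $c,C>0$ may depend on $d$, on the law of $g$, and on fixed exponents such as $\delta,\theta,\alpha,n,q$. They never depend on $\varepsilon$, $\tau$, the quasimomentum or the spectral parameter. An event is *overwhelming* if its complement has probability $O(\varepsilon^q)$ for every $q$.

# Chapter 1. Abstract operator-theoretic scheme

## §1. Reduction of the resolvent

**Lemma 1.1.** *Let $K,S$ be bounded selfadjoint operators and $V=K-S^2$. If $\operatorname{Im}z>0$ and $|z|>\|V\|$, then the operator $M=z-\sum_{n\ge0}z^{-n}SV^nS$ is invertible, and*
$$S(K-z)^{-1}S=I-zM^{-1}.\tag{1.1}$$

*Proof.* Put $G=S(K-z)^{-1}S$ and $G'=S(V-z)^{-1}S$. The resolvent identity gives $G=G'-G'G=G'-GG'$. Hence $I-G=(I+G')^{-1}$. By the Neumann series, $M=z(I+G')$. ∎

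**Lemma 1.2.** *Let $M_0$ be a bounded invertible normal operator, and let $M_0e=me$ with $\|e\|=1$. Put $w=|M_0|^{-1/2}$. If $\|wWw\|\le1/2$, then $\|(M_0-W)^{-1}\|\le2\|w\|^2$ and*
$$\big|m^2((M_0-W)^{-1}e,e)-m-(We,e)-(WM_0^{-1}We,e)\big|\le2\|wWw\|\,\|wWe\|\,\|wW^*e\|.$$

*Proof.* The operator $U=wM_0w$ is unitary. We have $(M_0-W)^{-1}=w(U-wWw)^{-1}w$ and $\|(U-wWw)^{-1}-U^{-1}\|\le2\|wWw\|$. It remains to use $M_0^*e=\overline me$ and the identity
$$(M_0-W)^{-1}=M_0^{-1}+M_0^{-1}WM_0^{-1}+M_0^{-1}W(M_0-W)^{-1}WM_0^{-1}.\qquad∎$$

## §2. Fluctuations of the powers of a random operator

Let $\omega=(\omega_j)$ be a finite family of independent variables. The superscript $(j)$ means that $\omega_j$ is replaced by an independent copy $\omega_j'$. For a Hilbert space valued function $y(\omega)$, the Efron–Stein inequality reads
$$\mathbb E\|y-\mathbb Ey\|^2\le\tfrac12\sum_j\mathbb E\|y-y^{(j)}\|^2.\tag{2.1}$$

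**Proposition 2.1** (see [PMT, Theorem 4.2]). *Let $X(\omega)$ be a bounded Hermitian random matrix, and put $\mathbf V=\frac12\sum_j\mathbb E[(X-X^{(j)})^2\,|\,\omega]$. Then, for every $q\in\mathbb N$,*
$$\mathbb E\operatorname{tr}(X-\mathbb EX)^{2q}\le C_q\,\mathbb E\operatorname{tr}\mathbf V^q,$$
*where $C_q$ depends only on $q$.*

Let $V=V(\omega)$ be a selfadjoint operator in the $L_2$-space of a finite measure.

**Condition 2.2.** *We have $\|V\|\le1$ and $\|V\|_{\infty\to\infty}\le C_0$. Moreover,*
$$V-V^{(j)}=B_j^*T_jB_j,\qquad \|T_j\|\le C_0,\qquad \sum_jB_j^*B_j\le C_0I,$$
*where the operators $B_j$ depend on $\omega$ but not on $\omega_j'$.*

Put $b=\max_j\|B_j\|_{\infty\to2}$.

**Lemma 2.3.** *Suppose that Condition 2.2 holds. Let $Y$ be a deterministic selfadjoint operator of finite rank, and let $e$ be a deterministic unit vector. Then, for $n,q\in\mathbb N$,*
$$\mathbb E\|Y(V^n-\mathbb EV^n)Y\|^{2q}\le C\,(\operatorname{rank}Y)\,\|Y\|_{2\to\infty}^{2q}\,\|Y\|^{2q}\,\mathbb Eb^{2q},\tag{2.2}$$
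$$\mathbb E\|Y(V^n-\mathbb EV^n)e\|^2\le C\,\|Y\|_{2\to\infty}^2\,\mathbb Eb^2.\tag{2.3}$$
*The constants depend only on $C_0$, $n$ and $q$.*

*Proof.* Expand $(V-B_j^*T_jB_j)^n-V^n$. In each term, single out the first factor $B_j^*$ and the last factor $B_j$. The term takes the form $V^iB_j^*\widetilde TB_jV^{i'}$ with $i,i'<n$ and $\|\widetilde T\|\le C$. We have
$$\|YV^iB_j^*\|=\|B_jV^iY\|\le Cb\|Y\|_{2\to\infty}.$$
Hence, for every $f$,
$$\sum_j\|Y((V^{(j)})^n-V^n)f\|^2\le Cb^2\|Y\|^2_{2\to\infty}\sum_{i'<n}\sum_j\|B_jV^{i'}f\|^2\le Cb^2\|Y\|_{2\to\infty}^2\|f\|^2.$$
Taking $f=e$ and using (2.1), we obtain (2.3). Taking $f=Yh$, we see that for $X=YV^nY$, considered on $\operatorname{Ran}Y$, one has $\|\mathbf V\|\le Cb^2\|Y\|^2_{2\to\infty}\|Y\|^2$. Proposition 2.1 gives (2.2). ∎

# Chapter 2. Random differential operators near the bottom of the spectrum

## §3. The spectral measure of a plane wave

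Let $N$ be a large integer. Extend the variables $\omega_j$, $j\in\{0,\dots,N-1\}^d$, periodically, and define $g_N$ by (0.1). In $L_2(\mathbb R^d/N\mathbb Z^d)$, consider the operator $\mathcal A_N(k)=(D+k)^*g_N(D+k)$. Let $\nu_k^N$ be the expectation of its spectral measure at the normalized constant function.

**Lemma 3.1.** *As $N\to\infty$, the measures $\nu_k^N$ converge weakly to a probability measure $\nu_k$ on $[0,\infty)$, which is weakly continuous in $k$. It has the following properties.*

$1^\circ$. *For $k\ne0$, we have $\int\lambda^{-1}d\nu_k\le|k|^{-2}$.*

$2^\circ$. *If $G$ is bounded and $y\mapsto G(y^2)$ has Lipschitz constant $L$, then $|\int G\,d\nu_k-\int G\,d\nu^N_k|\le CL/N$.*

$3^\circ$. *Let $G$ be bounded and continuous, let $\psi$ be bounded and measurable, and let $f\in L_2$ be such that $\widehat f$ vanishes outside $(-\pi,\pi)^d$. Then*
$$\mathbb E\|G(\mathcal A)f-\psi(D)f\|^2=\int\Big(\int|G(\lambda)-\psi(k)|^2\,d\nu_k(\lambda)\Big)|\widehat f(k)|^2\,dk.\tag{3.1}$$

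*Proof.* Waves propagate with speed at most $\Lambda^{1/2}$. Therefore $\cos(t\mathcal A^{1/2})$ acts on $L_{2,\mathrm{loc}}$, and we may define
$$p(x,t,k)=e^{-i\langle k,x\rangle}\,\mathbb E\big(\cos(t\mathcal A^{1/2})e^{i\langle k,\cdot\rangle}\big)(x),\qquad \Phi(t,k)=\int_Qp(x,t,k)\,dx.$$
The function $p$ is $\mathbb Z^d$-periodic in $x$, and $\Phi$ is continuous in $k$. On a ball of radius $cN$, the fields $g$ and $g_N$ have the same law. By stationarity and the finite speed of propagation,
$$\int\cos(t\sqrt\lambda)\,d\nu_k^N=\Phi(t,k),\qquad|t|\le cN.\tag{3.2}$$
Since $\int\lambda\,d\nu_k^N\le\Lambda|k|^2$, the measures are tight, locally uniformly in $k$. A finite measure on $[0,\infty)$ is determined by the integrals of $\cos(t\sqrt\lambda)$, $t\in\mathbb R$. This proves the convergence and the continuity in $k$.

The inequality $\mathcal A_N(k)\ge|D+k|^2$ gives $\int(\lambda+r)^{-1}d\nu_k^N\le(|k|^2+r)^{-1}$ for $r>0$. Letting $N\to\infty$ and then $r\to0$, we get $1^\circ$.

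Regard $\nu_k$ and $\nu_k^N$ as even measures in the variable $y=\pm\sqrt\lambda$. By (3.2), their Fourier transforms agree on $[-cN,cN]$. Let $\zeta$ be a Schwartz function with integral one and with spectrum in $[-c,c]$. The convolution of $G(y^2)$ with $N\zeta(Ny)$ has the same integral against both measures, and it differs from $G(y^2)$ by at most $CL/N$. This proves $2^\circ$.

Finally, let $\widehat f,\widehat h\in C_0^\infty((-\pi,\pi)^d)$. Expand $f$ in plane waves and $p$ in a Fourier series in $x$. The nonconstant modes of $p$ produce frequencies outside $(-\pi,\pi)^d$. Hence
$$\mathbb E(G(\mathcal A)f,h)=\int\Big(\int G\,d\nu_k\Big)\widehat f(k)\overline{\widehat h(k)}\,dk$$
for $G(\lambda)=\cos(t\sqrt\lambda)$. By the uniqueness property above, this holds for all bounded continuous $G$. By density, smoothness of $\widehat f,\widehat h$ can be dropped. Expanding the square, we obtain (3.1). ∎

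We denote by $\nu_{\varepsilon,\xi}$ the image of $\nu_{\varepsilon\xi}$ under the map $\lambda\mapsto\lambda/\varepsilon^2$. By scaling, (3.1) holds for $\mathcal A_\varepsilon$ and $\nu_{\varepsilon,\xi}$ whenever $\widehat f$ vanishes outside $(-\pi/\varepsilon,\pi/\varepsilon)^d$.

## §4. Incorporation of the operators in the abstract scheme

### 4.1. The operators $K$, $S$ and $V$

In the rest of this chapter, $0<\theta<1/(d+4)$ is fixed and $\varepsilon$ is sufficiently small. Put
$$N=\lceil\varepsilon^{-4d-1}\rceil,\qquad \ell=\varepsilon N,\qquad \mathbb T=\mathbb R^d/\ell\mathbb Z^d,\qquad \gamma=\varepsilon^{d-(d+3)\theta}.$$
The functions $e_p=\ell^{-d/2}e^{i\langle p,x\rangle}$, $p\in(2\pi/\ell)\mathbb Z^d$, form an orthonormal basis in $L_2(\mathbb T)$. We write $e=e_0$.

Fix an even function $\chi\in C_0^\infty(\{|p|<2\})$ with $0\le\chi\le1$ and $\chi=1$ for $|p|\le1$. Put
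$$a(p)=(1+\langle g^0p,p\rangle)^{-1},\qquad s(p)=\chi(\varepsilon^\theta p)\,a(p)^{1/2}.$$
For $\xi\in\mathbb R^d$, let $D_\xi=D+\xi$, and define the following operators in $L_2(\mathbb T)$:
$$K=K(\xi)=(D_\xi^*\,g_N(x/\varepsilon)D_\xi+I)^{-1},\qquad S=s(D_\xi),\qquad V=K-S^2.$$
Multiplication by $e^{i\langle\xi,x\rangle}$ identifies functions on $\mathbb T$ with quasiperiodic functions on $\mathbb R^d$ and turns $D_\xi$ into $D$.

The operators $K$, $D_\xi K$, $KD_\xi^*$ and $D_\xi KD_\xi^*$ are contractions. By the resolvent identity, their derivatives in $\xi$ are finite sums of products of their components and the entries of $g_N$. Consequently,
$$\|\partial_\xi^\beta V\|+\|\partial_\xi^\beta(D_\xi K)\|\le C_\beta\quad\text{for every multi-index }\beta.\tag{4.1}$$

### 4.2. Elliptic estimates

We use two facts from the elliptic theory. Both hold for $\mathbb Z^d$-stationary symmetric uniformly elliptic coefficients with a finite range of dependence, and hence for (0.1).

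**Proposition 4.1** (see [AKM, Theorems 3.3, 4.1 and Section 6.1]).

$1^\circ$. *There exist random functions $\phi_l$ and skew-symmetric matrices $\sigma_l$ of class $H^1_{\rm loc}$, $l=1,\dots,d$, such that $g\nabla(x_l+\phi_l)=g^0\nabla x_l+\operatorname{div}\sigma_l$ and*
$$\mathbb E\|(\phi_l,\sigma_l)\|^q_{L_2(j+Q)}\le C_q\log^q(2+|j|),\qquad j\in\mathbb Z^d,\ q\in\mathbb N.$$

$2^\circ$. *There exists a random $r_*\ge1$, with all moments finite, having the following property. If $\operatorname{div}g\nabla u=0$ for $|x|<r'$ and $r_*\le r\le r'$, then*
$$r^{-d}\int_{|x|<r}|\nabla u|^2\le C(r')^{-d}\int_{|x|<r'}|\nabla u|^2.$$

For $j\in(\mathbb Z/N\mathbb Z)^d$, let $Q_j\subset\mathbb T$ be the cube of side $(2R+1)\varepsilon$ on which $g_N(x/\varepsilon)$ may depend on $\omega_j$. Put
$$B_j=1_{Q_j}D_\xi K,\qquad b=\max_j\|B_j\|_{\infty\to2}.$$

**Lemma 4.2.** *On an overwhelming event, for all $\xi$ we have*
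$$\|K-a(D_\xi)\|\le C\varepsilon^{1-\theta},\qquad b\le C\varepsilon^{d/2-\theta}.\tag{4.2}$$

*Proof.* On each ball of radius $3$ in $\mathbb T$, the coefficient coincides with a rescaled copy of the field $g$. So Proposition 4.1 can be applied around each point $\varepsilon j$. The number of these points is polynomial in $\varepsilon^{-1}$. By the Chebyshev inequality, on an overwhelming event the following holds for all these copies:

- $\|(\phi_l,\sigma_l)\|_{L_2}\le\varepsilon^{-\theta}$ on every unit cell whose rescaled image meets the ball;
- $r_*\le\varepsilon^{-2\theta/d}$.

We work on this event and use quasiperiodic functions.

The first estimate follows from the smoothed two-scale expansion; compare [ZhP]. Let $u=a(D)h$, so that $\|u\|_{H^2}\le C\|h\|$. Take a partition of unity $\{\zeta_i\}$ on $\mathbb T$, subordinate to unit balls, with bounded overlap and bounded $C^2$-norms. Let $\varrho_\varepsilon$ be a standard mollifier at scale $\varepsilon$. Using the correctors attached to the $i$-th ball, and writing $\psi^\varepsilon=\psi(\cdot/\varepsilon)$, put
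$$u_i=\varrho_\varepsilon*(\zeta_iu),\qquad \widetilde u_i=u_i+\varepsilon\sum_l\phi_l^\varepsilon\,\partial_lu_i,\qquad\widetilde u=\sum_i\widetilde u_i.$$
Since $\sigma_l$ is skew-symmetric,
$$\operatorname{div}g_N^\varepsilon\nabla\widetilde u_i=\operatorname{div}g^0\nabla u_i+\varepsilon\sum_l\operatorname{div}\big((\phi_lg_N-\sigma_l)^\varepsilon\nabla\partial_lu_i\big).$$
Estimating the supremum of $\varrho_\varepsilon*f$ on each cell, we get $\|(\phi_l,\sigma_l)^\varepsilon(\varrho_\varepsilon*f)\|\le C\varepsilon^{-\theta}\|f\|$ for $f$ supported in the $i$-th ball. Also, $\|\varrho_\varepsilon*h-h\|_{H^{-1}}\le C\varepsilon\|h\|$. Therefore
$$\|\widetilde u-u\|+\|(-\operatorname{div}g_N^\varepsilon\nabla+1)\widetilde u-h\|_{H^{-1}}\le C\varepsilon^{1-\theta}\|h\|.$$
The energy inequality gives the first bound in (4.2).

Now let $\|h\|_\infty\le1$ and $u=Kh$. The maximum principle gives $|u|\le1$, so $|\operatorname{div}g_N^\varepsilon\nabla u|\le2$. Consider the balls with center $\varepsilon j$ and radii $2^{-i}$, $0\le i\le I$, where $r\le2^{-I}<2r$ and $r=\varepsilon^{1-2\theta/d}$. Let $u^i$ solve the homogeneous equation in the $i$-th ball with boundary values $u$.

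The root mean square of $\nabla(u-u^i)$ over the $i$-th ball is at most $C2^{-i}$. By the Caccioppoli inequality, that of $\nabla u^0$ over the unit ball is at most $C$. Write
$$u=u^0+\sum_{i<I}(u^{i+1}-u^i)+(u-u^I),$$
and apply Proposition 4.1($2^\circ$) to all terms but the last. It follows that the root mean square of $\nabla u$ over the ball of radius $r$ is bounded. This ball contains $Q_j$, so $\|B_jh\|\le Cr^{d/2}=C\varepsilon^{d/2-\theta}$. ∎

### 4.3. Verification of Condition 2.2

Both $K$ and $S^2$ lie between $0$ and $I$, so $\|V\|\le1$. The operator $K$ is a contraction in $L_\infty$, and $S^2$ is a convolution with a kernel bounded in $L_1$. Hence $\|V\|_{\infty\to\infty}\le C$.

The matrix $\Delta_j=(g_N^{(j)}-g_N)(x/\varepsilon)$ is supported in $Q_j$. The resolvent identity gives
$$B_j^{(j)}=(I-1_{Q_j}D_\xi K^{(j)}D_\xi^*\Delta_j)B_j,\tag{4.3}$$
$$K-K^{(j)}=B_j^*T_jB_j,\qquad T_j=\Delta_j-\Delta_jD_\xi K^{(j)}D_\xi^*\Delta_j.\tag{4.4}$$
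Here $\|T_j\|\le\Lambda+\Lambda^2$. Since the cubes $Q_j$ have bounded overlap, $\sum_jB_j^*B_j\le CI$. Thus Condition 2.2 holds.

We always have $b\le\ell^{d/2}$. Hence (4.2) implies that
$$\mathbb Eb^{2q}\le C_q\,\varepsilon^{(d-2\theta)q}.\tag{4.5}$$
Next, $0\le a-s^2\le\varepsilon^{2\theta}$, and $s(p)^2=a(p)$ for $|p|\le\varepsilon^{-\theta}$. So, on the event of Lemma 4.2,
$$\|V\|\le C\varepsilon^{2\theta};\qquad\|Ve_p\|\le C\varepsilon^{1-\theta}\ \text{ if }|\xi+p|\le2.\tag{4.6}$$

## §5. Threshold approximations at a fixed scale

### 5.1. The averaged symbol

For $n\ge1$, put $v_n(\xi)=\mathbb E(V(\xi)^ne,e)$. This function is real. It is even, because complex conjugation takes $V(\xi)$ to $V(-\xi)$. By (4.1), (4.6) and interpolation between $C^0$ and $C^4$,
$$\|v_n\|_{C^r(\mathbb R^d)}\le C_r,\qquad\|v_n\|_{C^2(\mathbb R^d)}\le C\varepsilon^\theta,\qquad|v_n(\xi)|\le C\varepsilon^{1-\theta}\ \text{ for }|\xi|\le2.\tag{5.1}$$

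The operator $\mathbb EV^n$ commutes with translations by $\varepsilon\mathbb Z^d$. Hence it couples $e_p$ and $e_{p'}$ only if $p-p'\in(2\pi/\varepsilon)\mathbb Z^d$. The support of $s$ has diameter less than $2\pi/\varepsilon$. Also, $(V(\xi)^ne_p,e_p)=(V(\xi+p)^ne,e)$. Therefore
$$\mathbb E\,SV^nS=(s^2v_n)(D_\xi).\tag{5.2}$$

Fix $J$ with $2\theta(J+1)\ge4d$, and put
$$m(p,z)=z-s(p)^2\Big(1+\sum_{n=1}^Jv_n(p)z^{-n}\Big).$$
Let $\kappa=(2+8\Lambda)^{-1}$, so that $a(p)\ge2\kappa$ for $|p|\le2$. On the ellipsoid $\mathcal U=\{p:a(p)\ge\kappa/2\}$ we have $s^2=a$. Below, the spectral parameter is subject to
$$\kappa\le\operatorname{Re}z\le2,\qquad\gamma\le\eta:=\operatorname{Im}z\le1.\tag{5.3}$$

**Lemma 5.1.** *There is a real even function $\mu$ on $\mathcal U$ such that $m(p,\mu(p))=0$ and*
$$\|\mu\|_{C^r(\mathcal U)}\le C_r,\qquad\|\mu-a\|_{C^2(\mathcal U)}\le C\varepsilon^\theta,\qquad-\langle p,\nabla\mu(p)\rangle\ge c|p|^2.\tag{5.4}$$
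*Under (5.3), we have $\eta/2\le\operatorname{Im}m(p,z)\le2\eta$ for all $p$. Moreover,*
$$m(p,z)=(z-\mu(p))\big(1+O(\max_{n\le J}|v_n(p)|)\big),\qquad p\in\mathcal U,\tag{5.5}$$
$$\ell^{-d}\sum_{p\in\xi+(2\pi/\ell)\mathbb Z^d}\frac{s(p)^2}{|m(p,z)|}\le C\varepsilon^{-d\theta}.\tag{5.6}$$

*Proof.* By (5.1) and the implicit function theorem, there is a unique real root $\mu(p)$ near $a(p)$, and it satisfies the first two bounds in (5.4). It is even by uniqueness. Hence $|\nabla(\mu-a)(p)|\le C\varepsilon^\theta|p|$, which gives the third bound.

The estimate of $\operatorname{Im}m$ follows from $|\operatorname{Im}z^{-n}|\le C\eta$. To get (5.5), divide $m(p,z)-m(p,\mu(p))$ by $z-\mu(p)$.

Outside $\mathcal U$ we have $|m|\ge\kappa/4$, so these points contribute at most $C\varepsilon^{-d\theta}$ to (5.6). On $\mathcal U$, the function $|z-\mu(p)|^{-1}$ and its gradient are $O(\eta^{-2})$. Thus its Riemann sum differs from the corresponding integral by $O(\eta^{-2}\ell^{-1})=O(1)$. Since $d\ge2$, (5.4) gives $r^{d-1}dr\le C|d\mu|$ along each ray. Hence the integral is at most $C\log(2/\eta)$. ∎

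### 5.2. Approximation of the Stieltjes transform

Put
$$M_0=m(D_\xi,z),\qquad w=|M_0|^{-1/2},\qquad Z_n=S(V^n-\mathbb EV^n)S,\qquad W(z)=\sum_{n=1}^Jz^{-n}Z_n.$$
We apply Lemma 2.3 with $Y=Sw$. By Lemma 5.1, $\|Y\|^2\le2/\eta$. The square of $\|Y\|_{2\to\infty}$ is the left-hand side of (5.6). Taking (4.5) into account, we obtain
$$\mathbb E\|wZ_ne\|^2\le C\gamma,\qquad \mathbb E\|wZ_nw\|^{2q}\le C_q(\ell\varepsilon^{-\theta})^d(\varepsilon^\theta\gamma/\eta)^q.\tag{5.7}$$
Here $q$ is arbitrary, while $\ell$ is polynomial in $\varepsilon^{-1}$. So, for each $z$ subject to (5.3), the event
$$\|wW(z)w\|\le\tfrac12(\gamma/\eta)^{1/2}\tag{5.8}$$
is overwhelming, uniformly in $z$ and $\xi$.

Let $\rho$ be the image of $\nu_{\varepsilon,\xi}$ under the map $\lambda\mapsto x=(1+\lambda)^{-1}$. Put
$$F(z)=\int\frac{d\rho(x)}{x-z},\qquad\Sigma(z)=\mathbb E\big(W(z)M_0^{-1}W(z)e,e\big).$$

**Proposition 5.2.** *Let $|\xi|\le2$, and let $z$ satisfy (5.3). Then $|\Sigma(z)|\le C\gamma$ and*
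$$a(\xi)F(z)=1-\frac z{m(\xi,z)}-\frac{z}{m(\xi,z)^2}\Big(\Sigma(z)+O\big(\gamma^{3/2}\eta^{-1/2}\big)\Big).\tag{5.9}$$

*Proof.* The bound for $\Sigma$ follows from the first inequality in (5.7). By Lemma 3.1($2^\circ$) and scaling,
$$F(z)=\mathbb E((K-z)^{-1}e,e)+O(\eta^{-2}\ell^{-1}).$$
The last term is $O(\varepsilon^{2d})$, since $\eta\ge\varepsilon^d$.

Consider the overwhelming event on which (4.6) and (5.8) hold. By (5.2) and the choice of $J$, the operator $M$ of Lemma 1.1 satisfies $\|M-(M_0-W)\|\le C\varepsilon^{4d}$. By (1.1) and Lemma 1.2, the inverses of $M$ and $M_0-W$ have norms $O(\eta^{-1})$. Hence they differ by $O(\varepsilon^{2d})$.

We have $Se=a(\xi)^{1/2}e$. Writing $m=m(\xi,z)$, we deduce from Lemmas 1.1 and 1.2 that, on this event,
$$a(\xi)((K-z)^{-1}e,e)=1-\frac zm-\frac z{m^2}\big((We,e)+(WM_0^{-1}We,e)+\mathcal R\big)+O(\varepsilon^{2d}),$$
where $|\mathcal R|\le(\gamma/\eta)^{1/2}\|wWe\|\,\|wW^*e\|$.

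The left-hand side and the explicit terms on the right are always bounded by a power of $\varepsilon^{-1}$. Thus the complementary event contributes $O(\varepsilon^{2d})$ to their expectations. Now take the expectation, using $\mathbb EW=0$ and (5.7). Since $|m|\le C$ and $\varepsilon^{2d}\le\gamma^{3/2}$, we arrive at (5.9). ∎

Put $\lambda_\varepsilon(\xi)=\mu(\xi)^{-1}-1$.

**Corollary 5.3.** *Let $|\xi|\le2$, $\gamma\le\eta\le1$ and $0\le E\le1+8\Lambda$. Then*
$$\nu_{\varepsilon,\xi}([E-\eta,E+\eta])\le\frac{C\eta^2}{(E-\lambda_\varepsilon(\xi))^2+\eta^2},\tag{5.10}$$
$$\int(x-a(\xi))^2\,d\rho(x)\le C\varepsilon^{2-2\theta}.\tag{5.11}$$
*In particular, for a sufficiently large constant $C_1$,*
$$\nu_{\varepsilon,\xi}\{|\lambda-\lambda_\varepsilon(\xi)|\le C_1\gamma\}>1/2.\tag{5.12}$$

*Proof.* Take $z=(1+E)^{-1}+i\eta$. Since $|\operatorname{Im}(z\overline m)|\le C\eta$, relations (5.5) and (5.9) give $\operatorname{Im}F(z)\le C\eta|z-\mu(\xi)|^{-2}$. The left-hand side of (5.10) does not exceed $2\eta\operatorname{Im}F(z)$. Also, $|(1+E)^{-1}-\mu(\xi)|\ge c|E-\lambda_\varepsilon(\xi)|$. This proves (5.10).

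By Lemma 3.1($2^\circ$), the integral in (5.11) equals $\mathbb E\|Ve\|^2+O(\ell^{-1})$. So (5.11) follows from (4.6).

Summing (5.10) with $\eta=\gamma$ over a grid of step $\gamma$, we see that the part of $[0,1+8\Lambda]$ outside the set in (5.12) has measure at most $C/C_1$. By (5.11), the half-line $\lambda>1+8\Lambda$ has measure $O(\varepsilon^{2-2\theta})$. ∎

## §6. The effective polynomial

**Theorem 6.1.** *There is a unique real polynomial $P$ of degree at most $d+1$ with the following property. Let $0<\delta<1$, $0<|k|\le1$ and $\Gamma=|k|^{d+2-\delta}$. Then*
$$\nu_k([E-\Gamma,E+\Gamma])\le\frac{C_\delta\,\Gamma^2}{(E-P(k))^2+\Gamma^2},\qquad0\le E\le2\Lambda|k|^2,\tag{6.1}$$
$$\nu_k\big((2\Lambda|k|^2,\infty)\big)\le C_\delta|k|^{2-\delta}.\tag{6.2}$$
*The polynomial $P$ is even, and $P(k)=\langle g^0k,k\rangle+O(|k|^4)$ as $k\to0$.*

By summation, (6.1) and (6.2) imply that
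$$\nu_k\{|\lambda-P(k)|\ge r|k|^2\}\le C\big(r^{-1}|k|^{d-\delta}+|k|^{2-\delta}\big),\qquad r>0.\tag{6.3}$$

*Proof.* It suffices to consider small $k$. Take $\theta=\delta/(d+4)$ and $\varepsilon_i=2^{-i}$, $i\ge i_0$, with $i_0$ large. Define
$$E_i(k)=\varepsilon_i^2\lambda_{\varepsilon_i}(k/\varepsilon_i),\qquad|k|\le2\varepsilon_i.$$
For $|k|\le\varepsilon_i$, apply (5.12) at the scales $\varepsilon_i$ and $\varepsilon_{i+1}$. We get two intervals, each carrying more than half of the same measure $\nu_k$. They must intersect, so
$$|E_i(k)-E_{i+1}(k)|\le C\varepsilon_i^{d+2-(d+3)\theta},\qquad|k|\le\varepsilon_i.$$
By (5.4), the functions $\xi\mapsto\varepsilon_i^{-2}(E_i-E_{i+1})(\varepsilon_i\xi)$ are bounded in $C^r$ on the unit ball for every $r$. Interpolation with a large $r$ gives
$$|\partial^\beta(E_i-E_{i+1})(k)|\le C\varepsilon_i^{d+2-\delta-|\beta|},\qquad|k|\le\varepsilon_i,\ |\beta|\le d+2.\tag{6.4}$$

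For $|\beta|\le d+1$, it follows that $\partial^\beta E_i(0)$ converges to a number $c_\beta$, with error $O(\varepsilon_i^{d+2-\delta-|\beta|})$. For $|\beta|=d+2$, summing (6.4) over the indices less than $i$ gives $|\partial^\beta E_i(k)|\le C\varepsilon_i^{-\delta}$ for $|k|\le\varepsilon_i$. Put $P(k)=\sum_{|\beta|\le d+1}c_\beta k^\beta/\beta!$. By Taylor's formula,
$$|E_i(k)-P(k)|\le C\varepsilon_i^{d+2-\delta},\qquad|k|\le\varepsilon_i.\tag{6.5}$$

Given $k$, choose $i$ with $\varepsilon_i/2<|k|\le\varepsilon_i$, and put $\xi=k/\varepsilon_i$. The number $\eta=\Gamma/\varepsilon_i^2$ lies in $[\gamma,1]$. Thus (5.10) and (6.5) imply (6.1). If $\lambda>2\Lambda|\xi|^2$, then $|(1+\lambda)^{-1}-a(\xi)|\ge c$. So (5.11) implies (6.2).

The polynomial $P$ is even, since all the $E_i$ are even. By (5.4) and (6.5), $P(k)-\langle g^0k,k\rangle=o(|k|^2)$, and hence this difference is $O(|k|^4)$.

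Finally, suppose that two polynomials of degree at most $d+1$ satisfy (6.3), possibly with different values of $\delta<1$. The argument with intersecting intervals shows that their difference is $o(|k|^{d+1})$, so it vanishes. Thus $P$ is unique and does not depend on $\delta$. ∎

## §7. Lower bound for the width of the spectral measure

**Condition 7.1.** *We have $g(x)=\omega_j\mathbf 1$ for $x\in j+Q$, where the variables $\omega_j$ take values in $[1,\Lambda]$ and have positive variance.*

In this section, Condition 7.1 is assumed, $|\xi|=1$, and $\mu_0=\mu(\xi)$.

**Lemma 7.2.** *There is $c_1\in(0,1)$ such that $\mathbb E|(W(\mu_0)e,e_p)|^2\ge cN^{-d}$ for $|p|\le c_1$.*

*Proof.* Put $y_p=(Ke,e_p)$ and
$$h_j(p)=\mathbb E\,y_p(\omega_j-\mathbb E\omega_j)=\tfrac12\mathbb E\,(y_p-y_p^{(j)})(\omega_j-\omega_j').$$
The derivative of $y_0$ in $\omega_j$ is $-\|B_je\|^2$. By (4.3), a change of $\omega_j$ changes $\|B_je\|$ by at most a bounded factor. Also, $\mathbb E[(\omega_j-\omega'_j)^2\,|\,\omega]\ge\operatorname{Var}\omega_0$. Hence
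$$-\sum_jh_j(0)\ge c\,\mathbb E\sum_j\|B_je\|^2=c\,\mathbb E\|D_\xi Ke\|^2\ge c.$$
In the last step we used $\|D_\xi Ke\|\ge|\xi|(Ke,e)\ge(1+\Lambda)^{-1}$.

We have $D_\xi K(\xi)e_p=e^{i\langle p,x\rangle}D_{\xi+p}K(\xi+p)e$. By (4.1), it follows that
$$\sum_j\|B_je_p-e^{i\varepsilon\langle p,j\rangle}B_je\|^2\le C|p|^2.$$
Together with (4.4) and the Cauchy inequality, this gives $\sum_j|h_j(p)-e^{-i\varepsilon\langle p,j\rangle}h_j(0)|\le C|p|$. Thus $\sum_j|h_j(p)|\ge c$ for $|p|\le c_1$. By Bessel's inequality,
$$\operatorname{Var}(Ve,e_p)=\operatorname{Var}y_p\ge c\sum_j|h_j(p)|^2\ge cN^{-d}.\tag{7.1}$$

For $n\ge2$, write
$$(V^{(j)})^n-V^n=\sum_{i=0}^{n-1}(V^{(j)})^i(K^{(j)}-K)V^{n-1-i},$$
and take the matrix element between $e$ and $e_p$. If $i\le n-2$, the $i$-th term is at most $Cb\,\ell^{-d/2}\|B_jV^{n-1-i}e\|$ in modulus. In the last term we interchange $\omega_j$ and $\omega_j'$, which preserves its law. The result is at most $Cb\,\ell^{-d/2}\|B_jV^{n-1}e_p\|$ in modulus. By (2.1), (4.2) and (4.6),
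$$\operatorname{Var}(V^ne,e_p)\le C\ell^{-d}\,\mathbb E\big[b^2(\|Ve\|^2+\|Ve_p\|^2)\big]\le CN^{-d}\varepsilon^{2-4\theta}.$$
This is negligible compared with (7.1). Since $s(\xi)s(\xi+p)\ge c$, the lemma follows. ∎

**Proposition 7.3.** *Let $d-1<\alpha<d$, and let $\theta$ satisfy $3(d+3)\theta<d-\alpha<1-\theta$. Put $\eta=d\,\varepsilon^\alpha|\log\varepsilon|$ and $H(y)=y^2/(y^2+\eta^2)$. Then, for small $\varepsilon$,*
$$\int H(x-\mu_0)\,d\rho(x)\ge c\,\varepsilon^d/\eta.\tag{7.2}$$

*Proof.* The choice of $\theta$ ensures that $\gamma\le\eta$ and
$$\varepsilon^{1-\theta}+\gamma+\eta^2+(\gamma/\eta)^{3/2}=o(\varepsilon^d/\eta).\tag{7.3}$$
Take $z=\mu_0+i\eta$. By (5.1) and (5.5), we have $\mu_0=a(\xi)+O(\varepsilon^{1-\theta})$ and $m(\xi,z)=i\eta(1+O(\varepsilon^{1-\theta}))$. So (5.9) gives
$$\int H(x-\mu_0)\,d\rho=1-\eta\operatorname{Im}F(z)=-\frac{\operatorname{Im}\Sigma(z)}\eta+O\big(\varepsilon^{1-\theta}+\gamma+(\gamma/\eta)^{3/2}\big).\tag{7.4}$$

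By (5.7), replacing $W(z)$ by the selfadjoint operator $W(\mu_0)$ changes $\Sigma(z)$ by $O(\eta\gamma)$. Hence
$$-\operatorname{Im}\Sigma(z)=\sum_p\frac{\operatorname{Im}m(\xi+p,z)}{|m(\xi+p,z)|^2}\,\mathbb E|(W(\mu_0)e,e_p)|^2+O(\eta\gamma).$$
All terms of the sum are nonnegative. By Lemmas 5.1 and 7.2, the sum is at least
$$c\,\varepsilon^d\,\ell^{-d}\sum_{|p|\le c_1}\frac\eta{(\mu(\xi+p)-\mu_0)^2+\eta^2}.$$
This Riemann sum may be replaced by the integral, with error $O(\eta^{-2}\ell^{-1})$. By (5.4), each ray from the origin in a fixed small cone around $\xi$ meets the level set $\{\mu=\mu_0\}$ within distance $c_1/2$ of $\xi$. Since $\mu$ is Lipschitz, the integral is bounded from below. Thus $-\operatorname{Im}\Sigma(z)\ge c\varepsilon^d-C\eta\gamma$. Now (7.3) and (7.4) imply (7.2). ∎

# Chapter 3. Homogenization problems for the wave equation

## §8. Approximation for the operators $\cos(\tau\mathcal A_\varepsilon^{1/2})$ and $\mathcal A_\varepsilon^{-1/2}\sin(\tau\mathcal A_\varepsilon^{1/2})$

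**Theorem 8.1.** *Let $d\ge2$, and let $g$ be given by (0.1). Let $P$ be the polynomial of Theorem 6.1, and let $\mathcal A_\varepsilon^\flat$ be as in Subsection 0.4. Then estimates (0.3) and (0.4) hold for every $\delta>0$, all $\tau\in\mathbb R$ and $0<\varepsilon\le1$.*

*Proof.* Fix $k_0\in(0,1]$ so that $P_\flat(k)\le2\Lambda|k|^2$ for $|k|\le k_0$.

First, suppose that $\widehat f$ is supported in $\{|\xi|\ge k_0/\varepsilon\}$. Then $\|f\|\le C\varepsilon\|f\|_{H^1}$ and $\||D|^{-1}f\|\le C\varepsilon\|f\|$. Since $\mathcal A_\varepsilon,\mathcal A_\varepsilon^\flat\ge|D|^2/2$, both estimates hold for such $f$.

For $|\xi|\le k_0/\varepsilon$ we use (3.1). Let $0<\delta<1/2$, and put
$$k=\varepsilon\xi,\qquad T=|\tau||\xi|,\qquad y=\frac{\sqrt\lambda}{|k|},\qquad y_0=\frac{\sqrt{P_\flat(k)}}{|k|},\qquad\gamma_k=|k|^{d-\delta}.$$
Note that $c\le y_0\le C$. Since $P_\flat-P=O(|k|^{d+2})$, estimates (6.1) and (6.3) remain true with $P_\flat$ in place of $P$. Integrating (6.3) against $2T^2r\,dr$ over $(0,1/T)$, we get, for every $T>0$,
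$$\int\min\{1,T^2|y^2-y_0^2|^2\}\,d\nu_k\le C(T\gamma_k+|k|^{2-\delta}).\tag{8.1}$$
Consequently,
$$\int|\cos Ty-\cos Ty_0|^2\,d\nu_k\le C\big((\varepsilon|\xi|)^{2-\delta}+|\tau||\xi|(\varepsilon|\xi|)^{d-\delta}\big).\tag{8.2}$$
By (3.1), this proves (0.3).

For the sine, the inner integral in (3.1) equals $|\xi|^{-2}I$, where
$$I=\int|\Psi(y)-\Psi(y_0)|^2\,d\nu_k,\qquad\Psi(y)=\frac{\sin Ty}y=\int_0^T\cos ty\,dt.$$
We claim that
$$I\le C\big(\min\{1,T^2\}|k|^{2-2\delta}+T\gamma_k\big).\tag{8.3}$$
If $T\le1$, then $|\Psi(y)-\Psi(y_0)|\le CT\min\{1,|y^2-y_0^2|\}$, and we apply (8.1) with $T$ replaced by $1$. If $T\gamma_k\ge1$, then $I\le C$ by Lemma 3.1($1^\circ$).

Let $1\le T\le\gamma_k^{-1}$. For $y\ge y_0/2$, we have $|\Psi(y)-\Psi(y_0)|\le C\min\{1,T|y^2-y_0^2|\}$, so (8.1) applies. Cover the remaining set by the intervals $n\gamma_k\le y^2\le(n+1)\gamma_k$ with $0\le n\gamma_k\le y_0^2/4$. By (6.1), each of them has measure at most $C\gamma_k^2$. Since $|\Psi(y)|\le\min\{T,y^{-1}\}$, their total contribution is at most
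$$C\big(T^2\gamma_k^2+\gamma_k\log(2/\gamma_k)\big)\le C(T\gamma_k+|k|^{2-2\delta}).$$
This proves (8.3).

Finally, $\min\{1,T^2\}\le T^{2\delta}$ and $|\tau|^{2\delta}\le\varepsilon^{-2d\delta}(1+\varepsilon^d|\tau|)$. Hence
$$|\xi|^{-2}I\le C\varepsilon^{2-(2d+2)\delta}(1+\varepsilon^d|\tau|)+C|\tau||\xi|^{-1}(\varepsilon|\xi|)^{d-\delta}.\tag{8.4}$$
Since $\delta$ is arbitrary, (0.4) follows. ∎

**Theorem 8.2.** *Under the assumptions of Theorem 8.1, for every $\delta>0$, all $\tau\in\mathbb R$ and $0<\varepsilon\le1$,*
$$\|\cos(\tau\mathcal A_\varepsilon^{1/2})-\cos(\tau(\mathcal A^0)^{1/2})\|_{H^{3/2}\to\mathfrak L}\le C_\delta(1+|\tau|)^{1/2}\varepsilon^{1-\delta},$$
$$\|\mathcal A_\varepsilon^{-1/2}\sin(\tau\mathcal A_\varepsilon^{1/2})-(\mathcal A^0)^{-1/2}\sin(\tau(\mathcal A^0)^{1/2})\|_{H^{1/2}\to\mathfrak L}\le C_\delta(1+|\tau|)^{1/2}\varepsilon^{1-\delta}.$$

*Proof.* The frequencies $|\xi|\ge k_0/\varepsilon$ are treated as before. For the others we have $\varepsilon|\xi|\le1$, so $(\varepsilon|\xi|)^{d-\delta}$ may be replaced by $(\varepsilon|\xi|)^{2-\delta}$ in (8.2) and (8.4). It remains to replace $y_0$ by $y_1=\langle g^0k,k\rangle^{1/2}/|k|$. Since $|y_0-y_1|\le C|k|^2$, we have
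$$|\cos Ty_0-\cos Ty_1|^2\le C\varepsilon^2|\tau||\xi|^3,\qquad|\xi|^{-2}|\Psi(y_0)-\Psi(y_1)|^2\le C\varepsilon^2(1+|\tau||\xi|).\qquad∎$$

## §9. Sharpness of the results with respect to time

For $s\ge0$, put
$$\mathcal E_s(\varepsilon,\tau)=\inf_{\psi\in L_\infty}\|\cos(\tau\mathcal A_\varepsilon^{1/2})-\psi(D)\|_{H^s\to\mathfrak L}.$$
The symbol $\psi$ may depend on $\varepsilon$ and $\tau$ arbitrarily. Thus the infimum covers all deterministic translation invariant linear models, including nonlocal and dissipative ones.

**Theorem 9.1.** *Suppose that Condition 7.1 holds. Let $s\ge0$.*

$1^\circ$. *If $d-1<\alpha<d$, then for all sufficiently small $\varepsilon$*
$$\sup_{0\le\tau\le\varepsilon^{-\alpha}}\mathcal E_s(\varepsilon,\tau)\ge c\,\varepsilon^{(d-\alpha)/2}|\log\varepsilon|^{-1/2}.$$

$2^\circ$. *There are no constants $C,\beta>0$ such that $\mathcal E_s(\varepsilon,\tau)\le C\varepsilon^\beta$ for all small $\varepsilon$ and all $0\le\tau\le\varepsilon^{-d}$.*

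*Proof.* We use the notation of Proposition 7.3. Let $y,y'$ be independent random variables, each distributed as $\sqrt\lambda$ under $\nu_{\varepsilon,\xi}$. Put $y_*=\lambda_\varepsilon(\xi)^{1/2}\ge c$.

The function $(1+y^2)^{-1}$ has Lipschitz constant at most one, and its value at $y_*$ is $\mu_0$. So (7.2) gives $\mathbb EH(y-y_*)\ge c\varepsilon^d/\eta$. By (5.12), with probability at least $1/2$ we have $H(y'-y_*)\le C(\gamma/\eta)^2$. Since $H^{1/2}$ is subadditive, $H(y-y_*)\le2H(y-y')+2H(y'-y_*)$. Using independence and (7.3), we obtain
$$\mathbb EH(y-y')\ge c\varepsilon^d/\eta.\tag{9.1}$$
By (5.10), the event $y<y_*/2$ has probability $O(\gamma)$. Hence
$$\mathbb E\big(1-H(y+y')\big)\le C(\eta^2+\gamma).\tag{9.2}$$

Put $\mathcal V(\tau,\xi)=\operatorname{Var}\cos\tau y=\frac12\mathbb E(\cos\tau y-\cos\tau y')^2$. We have
$$(\cos\tau y-\cos\tau y')^2=1+\tfrac12\cos2\tau y+\tfrac12\cos2\tau y'-\cos\tau(y-y')-\cos\tau(y+y'),$$
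and $\int_0^\infty\eta e^{-\eta\tau}\cos\tau r\,d\tau=1-H(r)\ge0$. Therefore (9.1), (9.2) and (7.3) give
$$\int_0^\infty\eta e^{-\eta\tau}\,\mathcal V(\tau,\xi)\,d\tau\ge c\varepsilon^d/\eta.$$
Since $\mathcal V\le1$, the part of this integral with $\tau>\varepsilon^{-\alpha}$ is at most $\exp(-\eta\varepsilon^{-\alpha})=\varepsilon^d$. So there is $\tau\le\varepsilon^{-\alpha}$ with $\mathcal V(\tau,\xi)\ge c\varepsilon^d/\eta$.

Fix this $\tau$. By (3.1), for every $\psi$ and every $f$ with $\widehat f$ supported near $\xi$,
$$\mathbb E\|\cos(\tau\mathcal A_\varepsilon^{1/2})f-\psi(D)f\|^2\ge\int\mathcal V(\tau,\xi')|\widehat f(\xi')|^2\,d\xi'.$$
The function $\mathcal V(\tau,\cdot)$ is continuous by Lemma 3.1. Concentrating $\widehat f$ at the unit vector $\xi$, we obtain $1^\circ$. Statement $2^\circ$ follows from $1^\circ$ with $d-\alpha<2\beta$. ∎

## §10. Homogenization of the Cauchy problem

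Let $u_\varepsilon$ be the solution of the problem
$$\partial_\tau^2u_\varepsilon=-\mathcal A_\varepsilon u_\varepsilon+f,\qquad u_\varepsilon(0)=\varphi_0,\qquad\partial_\tau u_\varepsilon(0)=\varphi_1,$$
with deterministic data. Let $u_\varepsilon^\flat$ be the solution of the same problem with $\mathcal A_\varepsilon^\flat$ in place of $\mathcal A_\varepsilon$. Duhamel's formula, Minkowski's inequality and Theorem 8.1 give the following result.

**Theorem 10.1.** *Let $\varphi_0\in H^{(d+1)/2}$, $\varphi_1\in H^{(d-1)/2}$ and $f\in L_{1,\rm loc}(\mathbb R;H^{(d-1)/2})$. Then, for every $\delta>0$, all $\tau\ge0$ and $0<\varepsilon\le1$,*
$$\|u_\varepsilon(\tau)-u_\varepsilon^\flat(\tau)\|_{\mathfrak L}\le C_\delta\,\varepsilon^{-\delta}(\varepsilon+\varepsilon^{d/2}\tau^{1/2})\Big(\|\varphi_0\|_{H^{(d+1)/2}}+\|\varphi_1\|_{H^{(d-1)/2}}+\|f\|_{L_1((0,\tau);H^{(d-1)/2})}\Big).$$

**Remark 10.2.** For $d=2$, the usual homogenized equation is therefore valid for $\tau=O(\varepsilon^{-\alpha})$ with any $\alpha<2$. For $d=3$, we have $P(k)=\langle g^0k,k\rangle+P_4(k)$ with a quartic form $P_4$. The corresponding dispersive equation is valid for any $\alpha<3$. This range includes the time $\varepsilon^{-2}$, at which a nonzero $P_4$ affects the solution in the principal order.

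## References

[AKM] S. Armstrong, T. Kuusi, J.-C. Mourrat, *Quantitative stochastic homogenization and large-scale regularity*, Grundlehren Math. Wiss. 352, Springer, 2019.

[AS] S. Armstrong, C. Smart, *Quantitative stochastic homogenization of convex integral functionals*, Ann. Sci. Éc. Norm. Supér. 49 (2016).

[BG] A. Benoit, A. Gloria, *Long-time homogenization and asymptotic ballistic transport of classical waves*, Ann. Sci. Éc. Norm. Supér. 52 (2019).

[BSu1] M. Sh. Birman, T. A. Suslina, *Second order periodic differential operators. Threshold properties and homogenization*, St. Petersburg Math. J. 15 (2004).

[BSu2] M. Sh. Birman, T. A. Suslina, *Operator error estimates in the homogenization problem for nonstationary periodic equations*, St. Petersburg Math. J. 20 (2009).

[BDH] A. Black, R. Drogin, F. Hernández, *Self-consistent equations and quantum diffusion for the Anderson model*, preprint, 2025.

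[B1] J. Bourgain, *On random Schrödinger operators on $\mathbb Z^2$*, Discrete Contin. Dyn. Syst. 8 (2002).

[B2] J. Bourgain, *On a homogenization problem*, J. Stat. Phys. 172 (2018).

[DSu] M. A. Dorodnyi, T. A. Suslina, *Homogenization of hyperbolic equations with periodic coefficients in $\mathbb R^d$: sharpness of the results*, arXiv preprint, 2020.

[Du] M. Duerinckx, *Non-perturbative approach to the Bourgain–Spencer conjecture in stochastic homogenization*, J. Math. Pures Appl. 176 (2023).

[DGR] M. Duerinckx, A. Gloria, M. Ruf, *A spectral ansatz for the long-time homogenization of the wave equation*, J. Éc. polytech. Math. 11 (2024).

[DSh] M. Duerinckx, C. Shirley, *A new spectral analysis of stationary random Schrödinger operators*, J. Math. Phys. 62 (2021).

[GNO] A. Gloria, S. Neukamm, F. Otto, *A regularity theory for random elliptic operators*, Milan J. Math. 88 (2020).

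[GO] A. Gloria, F. Otto, *The corrector in stochastic homogenization: optimal rates, stochastic integrability, and fluctuations*, arXiv:1510.08290.

[PMT] D. Paulin, L. Mackey, J. A. Tropp, *Efron–Stein inequalities for random matrices*, Ann. Probab. 44 (2016).

[SaSy] F. Santosa, W. W. Symes, *A dispersive effective medium for wave propagation in periodic composites*, SIAM J. Appl. Math. 51 (1991).

[SchS] M. Schäffner, B. Schweizer, *The time horizon for stochastic homogenization of the one-dimensional wave equation*, preprint, 2023.

[SSW] W. Schlag, C. Shubin, T. Wolff, *Frequency concentration and localization lengths for the Anderson model at small disorders*, J. Anal. Math. 88 (2002).

[ZhP] V. V. Zhikov, S. E. Pastukhova, *Operator estimates in homogenization theory*, Russian Math. Surveys 71 (2016).
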